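\documentclass[12pt,oneside,a4paper,leqno]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\swapnumbers
\newtheorem{propo}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ze}{\mathbb{Z}}
\newcommand{\action}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}

\begin{document}
\title{Extra symmetries of action-minimizing trajectories\\ in the $3$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the symmetric minimizers of the action of the three-body problem, in any dimension and for a homogeneous potential of any degree $-\alpha<0$, for all symmetry groups with trivial core that permute the bodies transitively. We do the same for all groups of cyclic type in dimension at least three. Each minimizer either is rigid or belongs to a single one-parameter family of reversible solutions, whose first member is the figure-eight. In particular the eight is the only minimizer for the cyclic group of order $6$, which answers a question of Chenciner. We also characterize the eight without imposing any of its reflection symmetries: it is the unique loop of least action among all choreographies whose curve meets itself after half a period. The proofs use no numerical computation.

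\vspace{12pt}
\noindent\emph{MSC Subj. Class}: Primary 70F07; Secondary 70F10, 70G75.
\end{abstract}

\section{Introduction and main results}

The rotating triangle of Lagrange and the figure-eight of Chenciner and Montgomery \cite{CM} are the two simplest choreographies of three equal masses, and both minimize the Lagrangian action. There is, however, a difference between them. The triangle has least action among all choreographies \cite{BT}, so its large symmetry group is a consequence of minimality. The twelve symmetries of the eight are instead imposed before one minimizes. The aim of this paper is to show that they too follow from minimality under a much weaker constraint, and more generally to determine the minimizers for a large class of symmetry groups of the $3$-body problem with potential homogeneous of degree $-\alpha$.

The existence of equivariant minimizers and the absence of collisions are well understood (see \cite{BFT,Ch,FT,Ma02}). Much less is known about what the minimizers are. Chenciner \cite{Ch} singled out their uniqueness and their possible extra symmetries as two global open problems. In the classification of Barutello, Ferrario and Terracini \cite{BFT}, three planar groups are candidates to produce the eight: the group $D_{12}$ of \cite{CM}, its dihedral subgroup $D_6$ and its cyclic subgroup $C_6$ (the index is the order). Chenciner asked whether their minimizers coincide. In \cite{BFT} the question is answered for $D_6$ and $D_{12}$ when $\alpha>2$, and is left open for $C_6$. For $\alpha=2$ the eight is unique by work of Montgomery \cite{Mo}. For the Newtonian potential, Stavriianov \cite{St} has recently given a computer-assisted proof that the $D_{12}$-minimizer is unique. In space, Marchal \cite{Ma00} imposed the twelve symmetries in a rotating frame. A branch of solutions of this kind joining the triangle to the eight was established, again by computer, in \cite{CGHLM}.

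The basic constraint that we consider is
\[
x_{\sigma(i)}(t+T)=\rho\, x_i(t),\qquad i=1,2,3,
\]
where $\rho\in O(d)$, $d\geq2$, and $\sigma$ is a permutation preserving the masses. If this is the only constraint, the symmetry group is of \emph{cyclic type}. If a time reflection is added, it is of \emph{dihedral type}. These are the groups with trivial core of \cite{BFT}; since $\rho$ need not have finite order, rotating frames are included. The group is \emph{transitive} if $\sigma$ is a $3$-cycle. As in \cite{BFT}, we set aside the groups which are not coercive or are bound to collisions (see~\ref{def:coercive}). A path is \emph{rigid} if its mutual distances are constant. Two paths are \emph{similar} if they differ by an isometry, a time translation, a relabelling and a change of units. We prove two main theorems.

\begin{maintheorem}\label{MT1}
Let $\alpha>0$. For each $\theta\in[0,\pi/3)$ there is a collisionless, non-rigid solution $p_\theta$ of the problem of three equal masses in $\R^3$, with the dihedral symmetry of Marchal, such that $p_0$ is the planar figure-eight and the following holds.

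Let $G$ be a coercive symmetry group, not bound to collisions, in dimension $d\geq2$. Suppose that $G$ is transitive, or that it is of cyclic type and $d\geq3$. Then either all $G$-equivariant minimizers are rigid and have the same mutual distances, or they are all similar to the same $p_\theta$. For groups of cyclic type the alternative is decided by table~\ref{table}.
\end{maintheorem}

\begin{table}[ht]
\caption{Minimizers for coercive groups of cyclic type}\label{table}
\begin{center}
\begin{tabular}{l|p{6.2cm}|l}
\hline
$\sigma$ & $\rho$ & \emph{Minimizers}\\
\hline
identity & any & rigid, equilateral\\
transposition & any, with $d\geq3$ & rigid, isosceles\\
$3$-cycle & $-1$ is a simple eigenvalue, and the largest argument $\theta\geq0$ of the other eigenvalues is less than $\pi/3$ & $p_\theta$\\
$3$-cycle & any other & rigid, equilateral\\
\hline
\end{tabular}
\end{center}
\end{table}

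A \emph{choreography} is an $H^1$ loop $x_i(t)=q(t+2\pi i/3)$ of three unit masses, of period $2\pi$, with center of mass at the origin. It is not required to be a solution.

\begin{maintheorem}\label{MT2}
Let $\alpha>0$, and let $x$ be a choreography in $\R^d$, $d\geq2$, whose curve $q$ has at least one of the following properties:
\begin{enumerate}
\item $q(t+\pi)=q(t)$ for some $t$;
\item the first Fourier harmonic of $q$ is contained in a line;
\item $d=2$, and the chord $q(t+\pi)-q(t)$ has a winding number different from $\pm1$.
\end{enumerate}
Then the action of $x$ is at least that of the figure-eight. Equality holds only if $x$ is the figure-eight, up to an isometry and a time translation.
\end{maintheorem}

Either theorem answers the question of Chenciner.

\begin{corollary}
For every $\alpha>0$ the groups $C_6$, $D_6$ and $D_{12}$ have the same minimizer. It is unique up to isometries and time translations.
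\end{corollary}

Let us describe the method. The potential is convex in the squared mutual distances. Hence every solution $p$ provides a lower bound for the action, in terms of the quadratic form $Q$ that governs variations of $p$ in a new space direction. When $p$ is a relative equilibrium, bounds of this kind appear in \cite{CD,BT,CF}. If the constraint leaves a direction unused, then $Q\geq0$ in that direction; this principle is familiar in semidefinite programming \cite{BM}.

These facts do not suffice for $C_6$. The form $Q$ of the eight is indefinite on the $C_6$-equivariant loops, and the convex relaxation of the problem is minimized by the triangle. The key step is to prove that $Q$ has exactly one negative direction, and that every competitor becomes orthogonal to it after a translation of time. This use of a symmetry resembles the balancing argument of Hersch \cite{He}. It gives uniqueness up to time translations, and uniqueness forces reversibility. We also use a rearrangement modelled on the monotonicity argument of Yu \cite{Yu}, an elementary case of Bott's study of twisted boundary conditions \cite{Bo}, and the reflection and torque argument of \cite{CM}.

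Our results do not determine the minimizers of the three remaining planar groups of \cite{BFT} with non-homographic minimizers: the line, the $2$-$1$-choreography and the Hill symmetry. For the first of them, section~\ref{sec:line} gives a negative answer to another question of \cite{BFT}: for some masses its minimizers are homographic at every angular velocity.

\section{Preliminaries}

\subsection{Settings and notation}

Let $m_1,m_2,m_3>0$ and $M=m_1+m_2+m_3$. The configurations on a line form the plane
\[
\D=\Big\{u\in\R^3:\sum m_iu_i=0\Big\},\qquad |u|^2=\sum m_i|u_i|^2 .
\]
The configurations in a Euclidean space $E$ form the space $\D\otimes E$, and we identify $\R^2$ with $\CC$. We write $u_{ij}=u_i-u_j$, so that
\begin{equation}\label{eq:leibniz}
M|u|^2=\sum_{i<j}m_im_j|u_{ij}|^2 .
\end{equation}
If $x$ and $u$ are paths of configurations in $E$ and $F$, then $x\oplus u$ is the path in the orthogonal sum $E\oplus F$ with these components. The \emph{action} is
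\[
\action(x)=\int_0^{2\pi}\Big(\frac12|\dot x|^2+\sum_{i<j}\frac{m_im_j}{|x_{ij}|^{\alpha}}\Big)dt\in(0,+\infty].
\]
Integrals without limits are over $[0,2\pi]$. A minimizer is always a global minimizer.

\subsection{Symmetry constraints}

A permutation preserving the masses acts orthogonally on $\D$. By homogeneity we can fix the time step, and we take
\[
T=\pi/3 .
\]

\begin{defi}\label{def:groups}
The equivariant paths of a group of \emph{cyclic type} are the $x\in H^1_{\rm loc}(\R,\D\otimes\R^d)$ such that
\[
x(t+T)=(\sigma\otimes\rho)\,x(t).
\]
For a group of \emph{dihedral type} one requires in addition
\[
x(-t)=(\kappa\otimes R)\,x(t).
\]
Here $\kappa$ is a permutation preserving the masses and $R\in O(d)$; both have square equal to the identity, and $\kappa\sigma\kappa=\sigma^{-1}$, $R\rho R=\rho^{-1}$. The space of equivariant paths is denoted by $\Lambda^G$.
\end{defi}

The Lagrangian of an equivariant path is $T$-periodic. For a group of cyclic type, time translations therefore preserve both $\Lambda^G$ and $\action$.

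\subsection{Coercivity and collisions}

\begin{defi}\label{def:coercive}
A group is \emph{coercive} if $\Lambda^G$ contains no nonzero constant path. It is \emph{bound to collisions} if every path in $\Lambda^G$ has a collision.
\end{defi}

If $G$ is coercive, the kinetic part of the action controls the $H^1$ norm. A minimizer then exists by the direct method, provided some path has finite action.

We shall use Marchal's theorem \cite{Ma02,Ch}, in the form proved in \cite{FT} for $0<\alpha<2$. It is elementary for $\alpha\geq2$, since collisions then have infinite action.

\begin{theorem}\label{marchal}
In dimension $d\geq2$, a path of finite action which minimizes the action among paths with the same endpoints has no collision at interior times.
\end{theorem}

A minimizer for a group of cyclic type is a fixed-end minimizer on every interval of length $T$. It is therefore a collisionless solution of Newton's equations, and in particular it is analytic.

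\section{The quadratic form of a solution}

Let $p$ be a collisionless solution whose mutual distances are $2\pi$-periodic. Set $w_{ij}=\alpha m_im_j|p_{ij}|^{-\alpha-2}$, and define the symmetric operator $W(t)$ on $\D$ by
\[
\langle Wu,u\rangle=\sum_{i<j}w_{ij}u_{ij}^2 .
\]
Newton's equations say that each coordinate of $p$ solves
\begin{equation}\label{eq:linear}
\ddot u+W(t)u=0 .
\end{equation}

\begin{defi}
The \emph{quadratic form of $p$} is
\[
Q(u)=\int\Big(|\dot u|^2-\sum_{i<j}w_{ij}|u_{ij}|^2\Big)dt .
\]
It is defined for paths $u$ in any dimension, and $Q(u\oplus v)=Q(u)+Q(v)$. We write $Q(u,v)$ for the associated real bilinear form.
\end{defi}

\begin{lemma}\label{le:compare}
For every path $y$, in any dimension,
\[
\action(y)\geq\action(p)+\tfrac12Q(y).
\]
Equality holds if and only if $|y_{ij}(t)|=|p_{ij}(t)|$ for all $i,j,t$. Moreover, for every path $u$,
\begin{equation}\label{eq:vertical}
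\action(p\oplus\varepsilon u)=\action(p)+\tfrac12\varepsilon^2Q(u)+O(\varepsilon^4).
\end{equation}
\end{lemma}

\begin{proof}
The function $s^{-\alpha/2}$ is strictly convex. Comparing it with its tangent at $s=|p_{ij}|^2$ gives
\[
\action(y)-\action(p)\geq\tfrac12\big(Q(y)-Q(p)\big),
\]
with the stated case of equality. An integration by parts shows that $Q(p)=0$. Formula \eqref{eq:vertical} is a Taylor expansion.
\end{proof}

A first consequence is the following known criterion (compare \cite{CD,BFT}).

\begin{lemma}\label{le:lagrange}
Let $\nu>0$, and suppose that $\int|\dot y|^2\geq\nu^2\int|y|^2$ for all $y\in\Lambda^G$. If $\Lambda^G$ contains an equilateral triangle rotating in its plane with angular speed $\nu$, then every minimizer is rigid and equilateral, with side $r$ given by $\alpha Mr^{-\alpha-2}=\nu^2$. For such a minimizer $W=\nu^2I$.
\end{lemma}

\begin{proof}
Scale the rotating triangle so that its side is $r$. By \eqref{eq:leibniz} it has $W=\nu^2I$. Thus it is a solution, and its form is nonnegative on $\Lambda^G$. Now apply~\ref{le:compare}.
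\end{proof}

\section{Transitive symmetry groups}\label{sec:transitive}

In this section the masses are equal to $1$. After relabelling, we can suppose that $(\sigma u)_i=u_{i-1}$, with indices modulo $3$, and that $\kappa$ exchanges $1$ and $2$.

\subsection{The components of an equivariant path}

For $\varphi\in[0,\pi]$ let
\[
Z_\varphi=\big\{u\in H^1_{\rm loc}(\R,\D\otimes\CC):u(t+T)=e^{i\varphi}\sigma u(t)\big\}.
\]
Let $X$ and $Y$ be the spaces of real elements of $Z_\pi$ and $Z_0$, respectively. If we decompose $\R^d$ into $\rho$-invariant planes and lines, the path space of a transitive group of cyclic type becomes a sum of copies of $X$, of $Y$, and of spaces $Z_\varphi$ with $0<\varphi<\pi$.

The sum $X+Y$ is the space of choreographies on a line. Its elements are determined by their \emph{generator} $q=u_3$. On $X$ we have $q(t+\pi)=-q(t)$, and on $Y$ we have $q(t+\pi)=q(t)$.

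The space $Z_\varphi$ has a Fourier basis consisting of rotating equilateral triangles:
\begin{equation}\label{eq:fourier}
u_j(t)=e^{i(kt\pm2\pi j/3)},\qquad k\in 3\varphi/\pi\mp2+6\ze .
\end{equation}
The least value of $|k|$ is
\[
\nu(\varphi)=|2-3\varphi/\pi| .
\]

The \emph{reversal} $u^*(t)=\kappa\,\overline{u(-t)}$ preserves $Z_\varphi$, $X$, $Y$ and the action. We call $u$ \emph{even} if $u^*=u$ and \emph{odd} if $u^*=-u$. On $X+Y$ this is the parity of the generator. The paths \eqref{eq:fourier} are even, and their multiples by $i$ are odd.

\subsection{The solutions $p_\theta$}

\begin{propo}\label{prop:main}
Let $0\leq\theta<\pi/3$. There is a collisionless, non-rigid solution $p_\theta=z\oplus h$, where $z\in X$ and $h\in Z_\theta$ are nonzero and odd, and $h\in Y$ if $\theta=0$. Its form $Q$ has the following properties.
\begin{enumerate}
\item On $Z_\theta$ the form is nonnegative and vanishes only on $\CC h$. On $Z_\varphi$, for $0\leq\varphi<\theta$, it is positive definite.
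\item $Q(\dot z)<0$. On the hyperplane $X_0=\{u\in X:Q(u,\dot z)=0\}$ the form is nonnegative and vanishes only on $\R z$.
\item Every element of $X$ has a time translate in $X_0$.
\item $Q$ is invariant under reversal, and all odd elements of $X$ belong to $X_0$.
\end{enumerate}
\end{propo}

With $z$ as vertical component and $h$ as horizontal component, the odd elements of $X\oplus Z_\theta$ are the paths with the symmetry of Marchal \cite{Ma00}. The odd elements of $X\oplus Y$ are the $D_{12}$-equivariant loops.

We divide the proof into five lemmas. Let $p=z\oplus h^1\oplus\dots\oplus h^5$ be a minimizer of $\action$ on $X\oplus(Z_\theta)^5$. This is the path space of a coercive group of cyclic type, so $p$ is a collisionless solution by~\ref{marchal}. Let $Q$ be its form.

Since $W(t+T)=\sigma W(t)\sigma^{-1}$, the \emph{monodromy} $u\mapsto\sigma^{-1}u(\cdot+T)$ acts on the $4$-dimensional space of real solutions of \eqref{eq:linear}. It preserves the Wronskian $\langle u,\dot v\rangle-\langle\dot u,v\rangle$, which is a symplectic form. The kernel of $Q$ on $Z_\varphi$ consists of the solutions of \eqref{eq:linear} that belong to $Z_\varphi$. It is thus the eigenspace of the monodromy for the eigenvalue $e^{i\varphi}$.

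\begin{lemma}\label{le:1}
The form $Q$ is nonnegative on $Z_\theta$. The component $z$ and at least one $h^a$ are nonzero, and $p$ is not rigid. The eigenvalues of the monodromy, with multiplicity, are $-1,-1,e^{i\theta},e^{-i\theta}$.
\end{lemma}

\begin{proof}
The five solutions $h^a$ of \eqref{eq:linear} are linearly dependent over $\CC$. After a unitary change of coordinates in $\CC^5$ we can suppose that $h^5=0$. By minimality and \eqref{eq:vertical}, $Q\geq0$ on $Z_\theta$.

If $z=0$, the same argument gives $Q\geq0$ on $X$. But then $p$ is a minimizer on $(Z_\theta)^5$, so $W=\nu(\theta)^2I$ by~\ref{le:lagrange}. As $\nu(\theta)>1$, the form is negative on the element of $X$ generated by $\cos t$. This contradiction shows that $z\neq0$. The function $z_{12}$ is $\pi$-antiperiodic, so it has a zero. Since $p$ is collisionless, some $h^a$ is nonzero.

If $p$ were rigid, it would be equilateral by symmetry, and $W$ would be a constant multiple of $I$. This is impossible, because no frequency in \eqref{eq:fourier} is common to $Z_\pi$ and $Z_\theta$, even up to sign.

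We have found the eigenvalues $-1$ and $e^{\pm i\theta}$. The last assertion follows because the generalized eigenspaces of a symplectic map for $1$ and $-1$ are symplectic, hence of even dimension.
\end{proof}

\begin{lemma}\label{le:2}
There is a time $t_0$ such that, for every $\varphi$, the form $Q$ is positive definite on $\{u\in Z_\varphi:u(t_0)=0\}$. This holds for every $t_0$ at which no nonzero element of the kernel of $Q$ on $Z_\theta$ vanishes.
\end{lemma}

\begin{proof}
Restriction to $[t_0,t_0+T]$ identifies all these subspaces with the same space $H^1_0$, and $Q$ with a form independent of $\varphi$. For $\varphi=\theta$ the form is nonnegative, and vanishes only on elements of its kernel. This proves the second assertion.

It remains to find such a $t_0$. This is immediate if the kernel has dimension $1$. Otherwise, by~\ref{le:1}, we have $\theta=0$ and the kernel is spanned by real solutions $u,v\in Y$ with nonzero Wronskian. Suppose that $u(t)$ and $v(t)$ are linearly dependent for all $t$. On an interval where $u\neq0$ write $v=fu$. The Wronskian is $\dot f|u|^2$, so $\dot f\neq0$. Equation \eqref{eq:linear} gives $\ddot fu+2\dot f\dot u=0$. Hence $u$ stays on a fixed line of $\D$ during this interval, and for all times by analyticity. This is absurd, since $u(t+T)=\sigma u(t)$ and $\sigma$ rotates $\D$ by $2\pi/3$.
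\end{proof}

\begin{lemma}\label{le:3}
Properties (ii) and (iii) of~\ref{prop:main} hold.
\end{lemma}

\begin{proof}
Differentiate the equation $\ddot p+Wp=0$, multiply by $\dot p$ and integrate. We obtain
\[
Q(\dot p)=\int\langle\dot Wp,\dot p\rangle\,dt=\frac12\int\sum_{i<j}\dot w_{ij}\,\frac{d}{dt}|p_{ij}|^2\,dt<0,
\]
because $w_{ij}$ is a decreasing function of $|p_{ij}|^2$ and $p$ is not rigid. Each $\dot h^a$ belongs to $Z_\theta$, where $Q\geq0$. Hence $Q(\dot z)<0$.

By~\ref{le:2}, $Q$ is positive definite on a subspace of $X$ of codimension $2$. A subspace of $X$ on which $Q\leq0$ has therefore dimension at most $2$. Let $u\in X_0$ satisfy $Q(u)\leq0$. Since $z$ is in the kernel of $Q$, the vectors $u,z,\dot z$ are pairwise $Q$-orthogonal, and $Q\leq0$ on their span. As $z$ and $\dot z$ are independent, $u$ is a combination of them. The condition $Q(u,\dot z)=0$ then gives $u\in\R z$. This proves (ii).

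For $u\in X$, the function $\tau\mapsto Q(u(\cdot+\tau),\dot z)$ is continuous and $\pi$-antiperiodic. It has a zero, which proves (iii).
\end{proof}

The extra symmetry appears in the next step.

\begin{lemma}\label{le:4}
After a time translation of $p$, the component $z$ is odd and property (iv) of~\ref{prop:main} holds.
\end{lemma}

\begin{proof}
Choose $\tau$ such that $z^*(\cdot+\tau)\in X_0$, and set $y=p^*(\cdot+\tau)$. Then $\action(y)=\action(p)$, and $Q$ is nonnegative on every component of $y$. By~\ref{le:compare}, $Q(y)=0$ and $y$ has the same mutual distances as $p$. By (ii), $z^*(\cdot+\tau)$ is a multiple of $z$; comparing $L^2$ norms, it is $\pm z$. The distances are $\pi$-periodic, so we may add $\pi$ to $\tau$ and suppose that the sign is negative.

Now replace $p$ by $p(\cdot-\tau/2)$. Then $z^*=-z$, and $p^*$ has the same distances as $p$. The latter fact means that $Q$ is invariant under reversal. In particular the even path $\dot z$ is $Q$-orthogonal to every odd element of $X$.
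\end{proof}

We need a rearrangement. Suppose that $u\in X+Y$ is nonzero and analytic, and is either an odd element of $X$ or an even element of $Y$. In both cases its generator satisfies $q(\pi-t)=q(t)$, and $|\dot q|$ is even and $\pi$-periodic. Define
\[
\hat q(t)=\int_0^t|\dot q(s)|\operatorname{sgn}(\cos s)\,ds .
\]
This function is odd, $\pi$-antiperiodic and strictly increasing on $[-\pi/2,\pi/2]$. Let $\hat u$ be the loop $(\hat q(t+2\pi i/3))_{i=1,2,3}$ with its center of mass subtracted. It is an odd element of $X$, and its kinetic energy is at most that of $u$.

Both $q$ and $\hat q$ are $2\pi$-periodic and symmetric about $\pi/2$. Reducing the arguments to $[-\pi/2,\pi/2]$, we see that $|\hat q(a)-\hat q(b)|\geq|q(a)-q(b)|$ for all $a,b$. Thus $|\hat u_{ij}|\geq|u_{ij}|$, and
\begin{equation}\label{eq:rearr}
0\leq Q(\hat u)\leq Q(u).
\end{equation}
The first inequality follows from (ii) and (iv). The second is strict unless $|\hat u_{ij}|=|u_{ij}|$ identically. Note also that
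\begin{equation}\label{eq:positive}
\hat u_{12}(t)=\hat q(T-t)+\hat q(T+t)>0\qquad\text{for }0\leq t\leq T .
\end{equation}

\begin{lemma}\label{le:5}
The kernel of $Q$ on $Z_\theta$ is a complex line spanned by an odd path, which can be taken real if $\theta=0$.
\end{lemma}

\begin{proof}
If $\theta>0$, the kernel is a complex line by~\ref{le:1}. The reversal is an antilinear involution of this line, so it has a nonzero odd element.

If $\theta=0$, the kernel is the complexification of the kernel on $Y$, which is the sum of an even and an odd part. An even $u\in Y$ has $u_{12}(0)=0$. If it were a nonzero element of the kernel, \eqref{eq:rearr} and \eqref{eq:positive} would give $0\leq Q(\hat u)<Q(u)=0$. So the even part is trivial. An odd solution satisfies $\kappa u(0)=-u(0)$ and $\kappa\dot u(0)=\dot u(0)$; hence any two odd solutions have zero Wronskian. By~\ref{le:1} the kernel on $Y$ is contained in a symplectic plane. It is therefore a line.
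\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By~\ref{le:5}, a unitary change of coordinates in $\CC^5$ brings $p$ to the form $z\oplus h$, with $h$ as required. Only the second assertion of (i) remains to be proved.

Take $t_0$ as in~\ref{le:2}. For $v\in\D\otimes\CC$, let $\langle H(\varphi)v,v\rangle$ be the minimum of $Q$ over the $u\in Z_\varphi$ with $u(t_0)=v$. It is attained at the solution of \eqref{eq:linear} on $[t_0,t_0+T]$ with end values $v$ and $e^{i\varphi}\sigma v$. Consequently
\[
H(\varphi)=A+e^{i\varphi}B+e^{-i\varphi}B^{\top},
\]
where $A=A^\top$ and $B$ are real $2\times2$ matrices. The form $Q$ is positive definite, or nonnegative, on $Z_\varphi$ if and only if the Hermitian matrix $H(\varphi)$ is. Moreover $H(\varphi)$ is singular exactly when $e^{i\varphi}$ is an eigenvalue of the monodromy. Since $\det H$ is an even trigonometric polynomial of degree at most $2$, lemma~\ref{le:1} gives
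\[
\det H(\varphi)=c\,(\cos\varphi-\cos\theta)(1+\cos\varphi),\qquad c\neq0 .
\]
The matrix $H(\theta)$ has one zero and one positive eigenvalue. If $c<0$, then by continuity $H$ is positive definite on $(\theta,\pi)$, so $H(\pi)\geq0$. This contradicts $Q(\dot z)<0$. Therefore $c>0$, and $H$ is positive definite on $[0,\theta)$.
\end{proof}

\subsection{The figure-eight}\label{sub:eight}

Let now $p=p_0=z\oplus h$, a planar solution. Since $z$ and $h$ are linearly independent, the motion does not take place on a fixed line. The weights $w_{ij}$ are $\pi$-periodic, so $X$ and $Y$ are $Q$-orthogonal. Thus
\begin{equation}\label{eq:four}
X+Y=X^{\rm odd}+X^{\rm even}+Y^{\rm odd}+Y^{\rm even}
\end{equation}
is a $Q$-orthogonal direct sum. By~\ref{prop:main}, $Q$ is nonnegative on $X^{\rm odd}+Y$, and vanishes there only on the span of $z$ and $h$. Lemma~\ref{le:compare} then gives the following.

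\begin{lemma}\label{le:odd}
An odd choreography $y$ in $\R^d$ satisfies $\action(y)\geq\action(p)$. If equality holds, then $y$ is the image of $p$ under a linear map $\R^2\to\R^d$, and has the same mutual distances.
\end{lemma}

In particular $p$ minimizes the action among $D_{12}$-equivariant loops: it is the figure-eight of \cite{CM}. We shall need two facts about its shape. In the Newtonian case they go back to \cite{CM}; we include a proof for every $\alpha$.

\begin{lemma}\label{le:shape}
The configuration $p(t)$ is not collinear for $0<t<T$, and $h(0)\neq0$.
\end{lemma}

\begin{proof}
Suppose that at some $t_1\in(0,T)$ the configuration is collinear, or has $|p_{13}|=|p_{23}|$. Then $p(t_1)$ is fixed by $g=1\otimes S$, respectively by $g=\kappa\otimes S$, where $S$ is a reflection of the plane. So is $p(-t_1)=-\kappa p(t_1)$. Set $y=gp$ on $[-t_1,t_1]$ and $y=p$ on the rest of $[-T,T]$, and extend $y$ as a choreography. It is odd and has the same action as $p$, so it is analytic by~\ref{le:odd}. Hence $y=p$, and $gp=p$ at all times.

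In the first case the motion takes place on a fixed line, which we have excluded. In the second case the triangle is always equilateral, by the choreography symmetry; but $p_3(0)=0$, because $p$ is odd. So there is no such $t_1$.

It follows that
\[
\frac{d}{dt}(p_{12}\wedge\dot p_{12})=(w_{23}-w_{13})\,p_{12}\wedge p_{13}
\]
has no zero in $(0,T)$. Since $p$ is odd, $\dot p_{12}(0)=0$. Thus $p_{12}\wedge\dot p_{12}$ has no zero in $(0,T)$ either.

Now apply \eqref{eq:rearr} to $u=z$. It gives $Q(\hat z)=0$, so $\hat z$ is a multiple of $z$. By \eqref{eq:positive}, $z_{12}$ has no zero in $[0,T]$. The ratio $h_{12}/z_{12}$ has derivative $(p_{12}\wedge\dot p_{12})/z_{12}^2$, so it is strictly monotone on $[0,T]$. If $h(0)=0$, then $h(T)=\sigma h(0)=0$, and the ratio would vanish at both ends.
\end{proof}

\begin{remark}\label{rem:isometry}
A linear map that preserves the sides of a nondegenerate triangle is an isometric embedding of its plane. Hence a linear image of $p$ with the same mutual distances is congruent to $p$.
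\end{remark}

\section{The classification}

In this section we prove Theorem~\ref{MT1}. It is the union of~\ref{prop:nontransitive}, \ref{prop:cyclic} and~\ref{prop:dihedral}. The \emph{angles} of $\rho$ are the numbers $\varphi\in[0,\pi]$ such that $e^{i\varphi}$ is an eigenvalue.

\begin{propo}\label{prop:nontransitive}
The first two rows of table~\ref{table} hold, for all masses preserved by $\sigma$. In each case the mutual distances of the minimizers are uniquely determined.
\end{propo}

\begin{proof}
Let $\sigma$ be the identity. The least angle $\varphi$ of $\rho$ is positive by coercivity, and $\int|\dot y|^2\geq(\varphi/T)^2\int|y|^2$ on $\Lambda^G$. There is a plane on which $\rho$ is a rotation by $\varphi$; this is true also if $\varphi=\pi$, for then $\rho=-I$. So~\ref{le:lagrange} applies.

Let $\sigma$ be a transposition and $d\geq3$. Choose an orthonormal basis of $\D$ with $\sigma e_1=-e_1$ and $\sigma e_2=e_2$, and write $x=e_1\otimes\xi_1+e_2\otimes\xi_2$. The constraint is
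\[
\xi_1(t+T)=-\rho\,\xi_1(t),\qquad \xi_2(t+T)=\rho\,\xi_2(t).
\]
By coercivity neither $1$ nor $-1$ is an eigenvalue of $\rho$. Hence $d\geq4$, and there are two orthogonal invariant planes carrying the greatest angle $\varphi_1$ and the least angle $\varphi_2$. Put $\nu_1=(\pi-\varphi_1)/T$ and $\nu_2=\varphi_2/T$. Then
\begin{equation}\label{eq:gram}
\action(x)\geq\int\Big(\frac{\nu_1^2|\xi_1|^2+\nu_2^2|\xi_2|^2}{2}+\sum_{i<j}\frac{m_im_j}{|x_{ij}|^\alpha}\Big)dt .
\end{equation}
The three squared distances are linear coordinates on the cone of Gram matrices of $(\xi_1,\xi_2)$. The integrand is therefore a strictly convex, proper function on this cone, with a unique minimum point. It is invariant under $\xi_1\mapsto-\xi_1$, so at the minimum $\xi_1\perp\xi_2$. This means that the triangle is isosceles, possibly collinear.

Let $\xi_1$ and $\xi_2$ have the optimal lengths, and rotate in the two planes with angular velocities $-\nu_1$ and $\nu_2$. This path is equivariant and gives equality in \eqref{eq:gram}. So every minimizer has the optimal Gram matrix at all times.
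\end{proof}

\begin{propo}\label{prop:cyclic}
The last two rows of table~\ref{table} hold.
\end{propo}

\begin{proof}
Let $\nu$ be the least value of $\nu(\varphi)$ over the angles of $\rho$. It is positive by coercivity. If it is attained on an invariant plane on which $\rho$ is a rotation, then~\ref{le:lagrange} applies, by \eqref{eq:fourier}. This includes the case in which it is attained at $\varphi=0$, for then $\rho=I$.

The only other possibility is that $-1$ is a simple eigenvalue, and that all the other angles have $\nu(\varphi)>1$, that is $\varphi<\pi/3$. Let $\theta$ be the largest of them. Then $\Lambda^G$ is the sum of one copy of $X$ and of spaces contained in $Z_\varphi$, with $\varphi\leq\theta$. It contains $p_\theta=z\oplus h$.

Let $y$ be a minimizer. By~\ref{prop:main}, after a time translation the form of $p_\theta$ is nonnegative on every component of $y$. By~\ref{le:compare} it vanishes on all of them, and $y$ has the same distances as $p_\theta$. So, omitting zero components,
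\[
y=az\oplus b_1h\oplus\dots\oplus b_nh,\qquad (a^2-1)\,z_{12}^2+(|b|^2-1)\,|h_{12}|^2=0,
\]
where $a$ is real and $b=(b_1,\dots,b_n)$. At a zero of $z_{12}$ we have $h_{12}\neq0$, so $|b|=1$. Then $a^2=1$, since $z_{12}$ is not identically zero. Thus $y$ is congruent to $p_\theta$.
\end{proof}

\begin{propo}\label{prop:dihedral}
The conclusion of Theorem~\ref{MT1} holds for transitive groups of dihedral type.
\end{propo}

\begin{proof}
Decompose $\R^d$ into irreducible subspaces for the group generated by $\rho$ and $R$. On each plane choose a complex coordinate such that $\rho=e^{i\varphi}$, with $0<\varphi<\pi$, and $Rv=-\bar v$. Then $\Lambda^G$ is a sum of spaces $Z_\varphi^{\rm odd}$ and of copies of the four spaces in \eqref{eq:four}. Let $\nu>0$ be as in the previous proof.

Suppose that $\nu$ is attained on a summand $Z_\varphi^{\rm odd}$, or on two lines with the same angle and opposite parities. By \eqref{eq:fourier}, $\Lambda^G$ contains a triangle rotating with speed $\nu$, and~\ref{le:lagrange} applies. Two cases remain.

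In the first, $\rho=I$ and $R=\pm I$. If $R=I$, then $x_1(0)=x_2(0)$ and $G$ is bound to collisions. If $R=-I$, then after doubling the unit of time $\Lambda^G$ is the space of odd choreographies. We conclude by~\ref{le:odd} and~\ref{rem:isometry}.

In the second, $\pi$ is an angle, all the corresponding summands have the same parity, and the other angles are less than $\pi/3$. For $u\in Z_\varphi$ we have
\[
u(\cdot+\pi/2)^*=e^{-3i\varphi}\,u^*(\cdot+\pi/2).
\]
Hence the time translation by $\pi/2$ exchanges $X^{\rm odd}$ with $X^{\rm even}$, and preserves the other summands up to rotations. We can therefore suppose that $X^{\rm even}$ does not occur.

If only $X^{\rm odd}$ and $Y^{\rm even}$ occur, then $x_1(\pi/2)=x_2(\pi/2)$ and $G$ is bound to collisions. Otherwise let $\theta$ be the largest angle different from $\pi$. Then $\Lambda^G$ contains $p_\theta$, and by~\ref{prop:main} the form of $p_\theta$ is nonnegative on every summand. We conclude as in~\ref{prop:cyclic}, with $a$ now a real vector.
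\end{proof}

\section{The line symmetry with a dominant mass}\label{sec:line}

For the line symmetry with angular velocity $\omega\notin\ze$, one minimizes among planar paths on $[0,\pi]$ whose bodies start on the line $\R$ and end on the line $e^{i\pi\omega}\R$. For $\alpha=1$ and nearly equal masses, it is shown in \cite{BFT} that the minimizers are not homographic when $\omega$ is close to $1/2$. At the end of section~5 of that paper it is asked whether such an $\omega$ exists for all masses. The answer is negative.

\begin{propo}
Let $\alpha=1$ and let the masses be $(\varepsilon,\varepsilon,1)$. If $\varepsilon$ is small enough, then for every $\omega\notin\ze$ all the minimizers for the line symmetry are Euler relative equilibria.
\end{propo}

\begin{proof}
After a reflection, we can write the final line as $e^{i\phi}\R$ with $\phi\in(0,\pi/2]$. Let $V_\phi$ be the space of $u\in H^1([0,1],\CC)$ with $u(0)\in\R$ and $u(1)\in e^{i\phi}\R$. Put $u=x_{13}$ and $v=x_{23}$. By \eqref{eq:leibniz} and a change of units, we have to minimize on $V_\phi\times V_\phi$ the functional
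\[
F(u,v)=k(u)+k(v)+\varepsilon k(u-v),\qquad k(u)=\int_0^1\Big(\frac{|\dot u|^2}{2\phi^2}+\frac1{|u|}\Big)dt .
\]
The functions $e^{i(\phi+n\pi)t}$, $n\in\ze$, form a real Fourier basis of $V_\phi$. Hence $\int_0^1|\dot u|^2\geq\phi^2\int_0^1|u|^2$. The \emph{lowest modes}, for which equality holds, are the real multiples of $e^{i\phi t}$ if $\phi<\pi/2$, and the functions $a\cos\phi t+ib\sin\phi t$, with $a,b$ real, if $\phi=\pi/2$. It follows that $k\geq3/2$, with equality only for lowest modes of constant modulus $1$. For $\phi=0$ we call the real constants lowest modes.

Suppose that there is a sequence of minimizers $(u_n,v_n)$ which are not Euler solutions, with $\varepsilon_n\to0$ and $\phi_n\to\phi\in[0,\pi/2]$. Comparison with $(e^{i\phi_nt},-e^{i\phi_nt})$ gives
\[
k(u_n)+k(v_n)\leq3+\tfrac52\varepsilon_n,\qquad k(u_n-v_n)\leq\tfrac52 .
\]
By the first inequality a subsequence converges uniformly to a pair $(u,v)$ of lowest modes of modulus $1$. By the second and Fatou's lemma, $1/|u-v|$ is integrable. The smooth function $u-v$ has therefore no zero in $[0,1]$, which forces $v=-u$.

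The second variation of $k$ at a path $y$ without zeros is
\[
k''(y)[\eta]=\int_0^1\Big(\frac{|\dot\eta|^2}{\phi_n^2}-\frac{|\eta|^2}{|y|^3}+\frac{3\langle y,\eta\rangle^2}{|y|^5}\Big)dt,\qquad\eta\in V_{\phi_n}.
\]
We claim that, for some $c>0$, it is at least $c\int_0^1|\eta|^2$ whenever $n$ is large and $y$ is uniformly close to $\pm u$. Otherwise a sequence of normalized variations would converge uniformly to a nonzero lowest mode $\eta$ with $\langle u(t),\eta(t)\rangle=0$ for all $t$. The list above shows that there is no such mode.

Near $2u$ the second variation of $k$ is at least $-\int_0^1|\eta|^2$. Hence, for large $n$, $F$ is strictly convex on a fixed uniform ball around $(u,-u)$. This ball contains $(u_n,v_n)$. It also contains a critical point of $F$ given by an Euler solution with the third body at rest in the middle. The two must coincide, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{MT2}}

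Let $p=z\oplus h$ be the figure-eight and $Q$ its form, as in section~\ref{sub:eight}. In the decomposition \eqref{eq:four}, the only summand on which $Q$ takes negative values is $X^{\rm even}$. For $u\in X+Y$ with generator $q$, define
\[
\ell_0(u)=q(0)-q(\pi),\qquad \ell_1(u)=\int q(t)\cos t\,dt .
\]
Both functionals vanish on the other three summands.

\begin{lemma}\label{le:functionals}
Let $u\in X^{\rm even}$ be nonzero. If $\ell_0(u)=0$ or $\ell_1(u)=0$, then $Q(u)>0$.
\end{lemma}

\begin{proof}
If $\ell_0(u)=0$, then $u_3(0)=0$. Since $u$ is even, $u_1(0)=u_2(0)$, and so $u(0)=0$. By~\ref{le:shape} we can take $t_0=0$ in~\ref{le:2}, which gives $Q(u)>0$.

For every choreography on a line the three pairs contribute equally to $Q$, so that
\[
Q(u)=3\int\big(\dot q^2-w_{12}u_{12}^2\big)dt .
\]
The generators $\cos2t$ and $\sin2t$ give elements of $Y$, with $u_{12}^2=3\sin^22t$ and $u_{12}^2=3\cos^22t$. Adding the two inequalities $Q\geq0$ we find
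\[
\int w_{12}\,dt\leq\frac{8\pi}{3}.
\]
If $u\in X^{\rm even}$ and $\ell_1(u)=0$, then $q=\sum a_k\cos kt$, where $k$ runs over the integers $k\geq5$ prime to $6$. For these integers $S=\sum k^{-2}=\pi^2/9-1<1/8$. By the Cauchy--Schwarz inequality,
\[
u_{12}^2\leq3\Big(\sum|a_k|\Big)^2\leq3S\sum k^2a_k^2 .
\]
Therefore $Q(u)\geq3\pi(1-8S)\sum k^2a_k^2>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT2}]
By~\ref{prop:main}, the form $Q$ on $X^{\rm even}$ is negative on $\dot z$ and positive definite on the $Q$-orthogonal complement of $\dot z$. The nonzero elements of $X^{\rm even}$ with $Q\leq0$ thus form two opposite convex cones. By~\ref{le:functionals}, each of $\ell_0$ and $\ell_1$ has a constant nonzero sign on each cone. Changing the sign of $\ell_1$ if necessary, we can suppose that these signs agree. Then no functional
\[
\ell_s=(1-s)\ell_0+s\ell_1,\qquad 0\leq s\leq1,
\]
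vanishes on the cones. By \eqref{eq:four}, $Q$ is nonnegative on the kernel of $\ell_s$ in $X+Y$, and vanishes there only on the span of $z$ and $h$.

Let $x$ be as in the statement. Applying $\ell_s$ to each coordinate, define
\[
\Gamma(s,\tau)=\ell_s\big(x(\cdot+\tau)\big)\in\R^d .
\]
The loop $\Gamma(0,\cdot)$ is the chord $q(\tau)-q(\tau+\pi)$, and $\Gamma(1,\cdot)$ is $\pm\pi$ times the first harmonic of $q$. In case (i) the first loop passes through the origin, and in case (ii) the second one does. In case (iii) the homotopy $\Gamma$ must pass through the origin, because a nondegenerate ellipse centered there has winding number $\pm1$.

In every case $\Gamma(s,\tau)=0$ for some $s$ and $\tau$. Set $y=x(\cdot+\tau)$. The form $Q$ is nonnegative on each coordinate of $y$, so~\ref{le:compare} gives
\[
\action(x)=\action(y)\geq\action(p).
\]
If equality holds, every coordinate of $y$ is a combination of $z$ and $h$, and $y$ has the same mutual distances as $p$. By~\ref{rem:isometry}, $y$ is congruent to the figure-eight.
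\end{proof}

\appendix
\section*{Glossary}
\begin{description}
\item[Bound to collisions, coercive:] definition~\ref{def:coercive}.
\item[Choreography:] before Theorem~\ref{MT2}.
\item[Cyclic or dihedral type:] definition~\ref{def:groups}.
\item[Even, odd, generator, reversal:] beginning of section~\ref{sec:transitive}.
\item[Monodromy:] before lemma~\ref{le:1}.
\item[Rigid, similar, transitive:] before Theorem~\ref{MT1}.
\end{description}

\end{document}
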